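\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\EQ}{\mathbb{E}_{\mathbb{Q}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Vlasov--Poisson from Coulomb Particles]{Renormalized Solutions of the 3D Vlasov--Poisson System as Limits of Coulomb Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the 3D Vlasov--Poisson system, for all times and all initial data of finite energy, from $N$ point charges with the exact Coulomb repulsion and a viscosity in the position variables which may vanish as fast as $N^{-1}(\log N)^{5}$. Every limit is a renormalized solution.
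\end{abstract}

\maketitle

\section{Introduction}
The subject of this note is the Vlasov--Poisson system in $(0,T)\times\R^3\times\R^3$:
\begin{equation}\label{eq:VP}
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad f(0)=f_0,\\
&E=K\star\rho_f,\qquad \rho_f=\int f\,dv .
\end{aligned}
\end{equation}
Here $T>0$ is arbitrary, $f_0$ is a probability density, and
\begin{equation}\label{eq:K}
K(x)=-\gamma\nabla g(x)=\frac{\gamma x}{4\pi|x|^3},\qquad g(x)=\frac1{4\pi|x|},
\end{equation}
with $\gamma=1$ for charges and $\gamma=-1$ for masses. A long-standing problem is to obtain \eqref{eq:VP} as the limit of $N$ particles which interact through the force \eqref{eq:K}, without any cutoff. We study its vanishing viscosity version
\begin{equation}\label{eq:N}
\begin{aligned}
dX_i&=V_i\,dt+\sqrt{2\nu}\,dB_i,\\
dV_i&=\frac1N\sum_{j\neq i}K(X_i-X_j)\,dt+\sqrt{2\kappa}\,dW_i,\qquad i=1,\dots,N,
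\end{aligned}
\end{equation}
where $\nu=\nu_N\in(0,1]$ and $\kappa=\kappa_N\in[0,1]$. We write $Z_i=(X_i,V_i)$. The initial data $Z_i(0)$ have law $f_0$, the processes $B_i,W_i$ are standard Brownian motions in $\R^3$, and all of them are independent.

Without noise, the limit is classical for Lipschitz forces \cite{BH,Do}, and it was proved in \cite{HJ} for forces of size $|x|^{-\alpha}$ with $\alpha<1$. For the force \eqref{eq:K} it is known for monokinetic data \cite{Se}, and after a cutoff at distance $N^{-1/3+\eps}$ \cite{LP} or $N^{-5/12+\eps}$ \cite{FP}. Bresch, Duerinckx and Jabin \cite{BDJ} treated square integrable forces by duality for the Liouville equation, and this method was extended to the 2D Coulomb force in \cite{DJ}. For fixed $\kappa>0$ the repulsive 3D Coulomb force is covered by \cite{FW,JW}, but the limit is then the Vlasov--Poisson--Fokker--Planck system. Closest to our problem is the theorem of Nam and Nguyen \cite{NN}. They take $\nu=0$ and $\kappa=N^{-\delta}$ with $\frac12<\delta<1$, they reach all forces of size $|x|^{-\alpha}$ with $\alpha<2$ in three dimensions, and they leave open the Coulomb case $\alpha=2$.

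In the above derivations of the Vlasov equation with a singular force, the particles are compared with a solution which is known to be regular. On the other hand, the repulsive system \eqref{eq:VP} has global renormalized solutions for every datum of finite energy, see \cite{BBC,ACF}. Our main result reaches the Coulomb force in this whole class. Let $\C=C([0,T];\R^6)$ and let $\mu^N=\frac1N\sum_i\delta_{Z_i(\cdot)}\in\mathcal P(\C)$ be the empirical measure of the trajectories. The remaining definitions are in Section \ref{sec:Pre}.

\begin{theorem}\label{teo:main}
Let $\gamma=1$ and let $f_0\in L^1(\R^6)$ be a probability density such that
\begin{equation}\label{eq:energy}
\iint|v|^2f_0\,dxdv+\iint g(x-y)\rho_{f_0}(x)\rho_{f_0}(y)\,dxdy<\infty .
\end{equation}
Assume that, as $N\to\infty$,
\begin{equation}\label{eq:nu}
\nu\to0,\qquad\kappa\to0,\qquad\frac{N\nu}{(\log N)^4}\to\infty .
\end{equation}
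Then the laws of $\mu^N$ are tight. If $\mu$ is the limit in law of a subsequence, then almost surely the time marginals of $\mu$ have densities $f(t)$, and $f$ is a renormalized solution of \eqref{eq:VP}.
\end{theorem}

For better data the whole sequence converges with a rate, and the attractive case can be treated as well. Set
\begin{equation}\label{eq:eps}
\eps_N=\sqrt\nu+\sqrt\kappa+\frac1{\sqrt\nu}\cdot
\begin{cases}N^{-1/2}(\log N)^2&\text{if }\gamma=1,\\ N^{-4/9}&\text{if }\gamma=-1.\end{cases}
\end{equation}

\begin{theorem}\label{teo:chaos}
Let $\gamma=\pm1$ and let $f\ge0$ be a bounded weak solution of \eqref{eq:VP} with compact support in $[0,T]\times\R^6$. Let $\bar Z_i$ be the characteristic of $f$ which starts at $Z_i(0)$. There are $C,c>0$, depending only on $f$ and $T$, such that for all $N\ge3$
\[
\EE\Big[1\wedge\sup_{t\le T}|Z_1(t)-\bar Z_1(t)|\Big]\le C\eps_N^{\,c}.
\]
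\end{theorem}

The curves $\bar Z_i$ are independent, so this gives propagation of chaos whenever $\eps_N\to0$. For $f_0\in C^1_c(\R^6)$ such a solution exists for every $T$ and for both signs \cite{Pf,Sc}.

Under \eqref{eq:nu} one may take $\kappa=0$ and $\sqrt\nu=N^{-1/2}(\log N)^{5/2}$. The amplitude of the noise is then far below the interparticle distance $N^{-1/3}$ and the cutoff of \cite{FP}. Up to logarithms it is the size of the statistical fluctuations of $\mu^N$. One may also take any of the values $\kappa=N^{-\delta}$ of \cite{NN}, together with some $\nu\ll\kappa$.

The obstacle to Theorem \ref{teo:main} is that the energy gives no useful bound on the force acting on a particle, while there is no regular solution to compare with. Crippa and Spirito \cite{CS} met a similar obstacle in the inviscid limit of the 2D Navier--Stokes equations. Building on \cite{DPL}, they regard the approximate equation as a linear one with a given field, test it against a backward transport problem, and deduce renormalization from the resulting duality formula. They never pass to the limit in the nonlinear term. Theorem \ref{teo:main} is modelled on their result. We too deduce renormalization from a duality formula, which we obtain from a stability estimate for the trajectories in a given field.

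For particles the field cannot simply be regarded as given, because it contains the reaction of all the other particles to the one being transported. We remove this reaction by a change of probability. Girsanov transforms which remove a few particles were used by Jabir, Talay and Toma\v sevi\'c \cite{JTT} at fixed viscosity. Two points allow us to go down to \eqref{eq:nu}. First, the viscosity in $x$ only has to absorb the \emph{impulses} given to the other particles, and not the forces. Second, the sum of the squares of these impulses is of order $N^{-1}$ up to logarithms, even if the other particles form clusters. This follows from a geometric estimate on repeated encounters, Lemma \ref{lem:enc}.

Finally, we stress that the viscosity in the position variables is essential to the proof. The case $\nu=0$, and in particular the deterministic problem, is not settled here.

\section{Preliminaries}\label{sec:Pre}
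We write $z=(x,v)$, we denote by $|A|$ the Lebesgue measure of a set and by $\|\cdot\|_p$ the norm of $L^p$, and we endow $\mathcal P(\C)$ with the narrow topology. The total variation of a curve $y$ on $[0,T]$ is $\Var y$. Unless otherwise stated, constants $C$ depend only on $T$ and on the data.

\subsection{Renormalized solutions and the Coulomb kernel}
If $f\in L^\infty(0,T;L^1(\R^6))$ then $E=K\star\rho_f$ is locally integrable, so the following definition makes sense.

\begin{definition}\label{def:ren}
A nonnegative function $f\in L^\infty(0,T;L^1(\R^6))$ is a renormalized solution of \eqref{eq:VP} if, with $E=K\star\rho_f$, for all $\beta\in C^1(\R)\cap L^\infty(\R)$ and all $\chi\in C^\infty_c([0,T)\times\R^6)$
\begin{equation}\label{eq:ren}
\iint\beta(f)\,(\partial_t\chi+v\cdot\nabla_x\chi+E\cdot\nabla_v\chi)\,dzdt+\int\beta(f_0)\chi(0,z)\,dz=0 .
\end{equation}
\end{definition}

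For $0<\delta\le1$ let $k_\delta(x)=\max(|x|,\delta)^{-3}$ and $K_\delta(x)=\gamma xk_\delta(x)/4\pi$. Then
\begin{gather}
\int_{|x|\le\delta}|K|\,dx=\delta,\qquad\|K-K_\delta\|_1\le\delta,\qquad\int_{|x|\le1}k_\delta\,dx\le C(1+|\log\delta|),\label{eq:K1}\\
|K_\delta(x)-K_\delta(y)|\le C|x-y|\,\big(k_\delta(x)+k_\delta(y)\big).\label{eq:K2}
\end{gather}
To check \eqref{eq:K2}, use the mean value theorem if $2|x-y|\le\max(|x|,\delta)$, and otherwise bound $K_\delta(x)$ and $K_\delta(y)$ separately. Let $\varpi(r)=r(1-\log r)$ for $0\le r\le1$ and $\varpi(r)=1$ for $r\ge1$. This function is concave and nondecreasing. Choosing $\delta=1\wedge|y-y'|$ we find, for all $\rho\ge0$ with $\|\rho\|_1\le1$,
\begin{equation}\label{eq:K3}
\int|K(x-y)-K(x-y')|\,\rho(x)\,dx\le C(1+\|\rho\|_\infty)\,\varpi(|y-y'|).
\end{equation}
Lastly, $K^r=K\one_{|x|>r}$ is the field of a uniformly charged sphere of radius $r$, whose potential is $\min(g,1/4\pi r)$. Hence, for distinct points $x_1,\dots,x_n$,
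\begin{equation}\label{eq:K4}
\Big\|\sum_jK^r(\cdot-x_j)\Big\|_2^2\le\sum_{j\ne l}g(x_j-x_l)+\frac n{4\pi r}.
\end{equation}

\subsection{The particle system}
We shall also use \eqref{eq:N} with $n=N-1$ particles, keeping the factor $1/N$ in front of the force.

\begin{lemma}\label{lem:ex}
Let $\gamma=\pm1$ and $n\le N$. The system \eqref{eq:N} with $n$ particles has a unique global strong solution, and no collision occurs. If $\gamma=1$ and \eqref{eq:energy} holds, then
\begin{equation}\label{eq:en}
\sup_{t\le T}\EE\Big[\frac12\sum_i|V_i(t)|^2+\frac1N\sum_{i<j}g(X_i(t)-X_j(t))\Big]\le Cn .
\end{equation}
\end{lemma}

\begin{proof}
For the existence we use the It\^o--Tanaka trick, as in \cite{FGP}, and we let constants depend on $N$ and $\nu$. Fix an initial configuration with distinct positions. The coefficients are smooth away from collisions, so there is a unique solution up to a maximal time $\zeta$. Let $G_t$ be the centered Gaussian density on $\R^3$ with covariance $(4\nu t+\frac43\kappa t^3)I$. For $\lambda\ge1$ set
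\[
u(x,v)=\int_0^\infty e^{-\lambda t}\,(|K|\star G_t)(x+tv)\,dt .
\]
This function is nonnegative, it is smooth for $x\neq0$, and there
\[
(v\cdot\nabla_x+2\nu\Delta_x+2\kappa\Delta_v)u=\lambda u-|K| .
\]
By scaling, $|\nabla(|K|\star G_t)|\le Ct^{-3/2}$, so that $|\nabla_vu|\le C\lambda^{-1/2}$. Also $(|K|\star G_t)(y)\le C(|y|^2+t)^{-1}\le C|y|^{-1/2}t^{-3/4}$. With $t_*=|x|/|v|\in(0,\infty]$ we obtain
\[
u(x,v)\le C|x|^{-1/2}\int_0^\infty|1-t/t_*|^{-1/2}t^{-3/4}e^{-t}\,dt\le C|x|^{-1/2},
\]
and therefore $\lambda u\le\frac14|K|+C_\lambda$.

Let $S=\sum_{i\ne j}|K(X_i-X_j)|$. Let $\zeta_l\uparrow\zeta$ be the exit times from compact sets which exhaust the configurations without collisions. It\^o's formula for $\sum_{i\ne j}u(Z_i-Z_j)$ gives
\[
\EE\int_0^{T\wedge\zeta_l}S\,dt\le\sum_{i\neq j}u(Z_i(0)-Z_j(0))+C_\lambda+\Big(\frac14+C\lambda^{-1/2}\Big)\EE\int_0^{T\wedge\zeta_l}S\,dt .
\]
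Taking $\lambda$ large we see that $\int_0^{T\wedge\zeta}S\,dt<\infty$ almost surely. Thus velocities and positions have finite limits at time $T\wedge\zeta$, and $\zeta\le T$ is possible only if two positions meet at time $\zeta$. But, as long as the velocities stay below a given level, $X_i-X_j$ is a Brownian motion in $\R^3$ with a bounded adapted drift. By Girsanov's theorem it does not hit the origin. Hence $\zeta>T$.

Now let $\gamma=1$ and call $H(t)$ the quantity in brackets in \eqref{eq:en}. Since $g$ is harmonic away from the origin, $H(t)-3\kappa nt$ is a local martingale. It is bounded from below on $[0,T]$, so it is a supermartingale, and \eqref{eq:en} follows.
\end{proof}

\subsection{Repeated encounters}
A typical straight trajectory meets a moving ball of radius $b$ with probability of order $b^2$, and then spends in it a time of order $b$. The second moment of this time is thus of order $b^4$. The next lemma shows that almost the same bound holds for any family of curves with bounded density in phase space and with velocities of bounded variation. The proof of \eqref{eq:enc1} is modelled on C\'ordoba's $L^2$ argument for the Kakeya problem \cite{Co}. The idea of cutting a trajectory into pieces on which the velocity is almost constant is also central in \cite{Pf,Sc}.

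\begin{lemma}\label{lem:enc}
Let $L\ge1$ and $0<b\le2$. Let $\tau\in[0,T]$ be a random variable and $x(t)$, $0\le t\le\tau$, a random curve in $\R^3$ whose velocity $v=\dot x$ is absolutely continuous. Assume that $|v|\le L$ on $[0,\tau)$, that $\int_0^\tau|\dot v|\,dt\le L$, and that
\begin{equation}\label{eq:dens}
\PP\big(t<\tau,\ (x(t),v(t))\in A\big)\le L|A|
\end{equation}
for all $t$ and all Borel sets $A\subset\R^6$. Given a deterministic right-continuous curve $y:[0,T]\to\R^3$, let $O$ be the measure of the set $S=\{t<\tau:|x(t)-y(t)|\le b\}$. Then
\begin{align}
\EE\,O^2&\le CL^5\,b^{15/4},\label{eq:enc1}\\
\EE\,O^2&\le CL^5\,b^4\,(1+\Var y)\log^2(4/b),\label{eq:enc2}
\end{align}
where $C$ depends only on $T$.
\end{lemma}

\begin{proof}
Given an integer $m\ge1$, divide $[0,\tau]$ into $m$ intervals on which $t+\int_0^t|\dot v|$ has equal increments. For $s<s'$ let $q(s,s')=(y(s')-y(s))/(s'-s)$. The corresponding quotient for $x$ is the mean of $v$ over $[s,s']$. Hence, if $s<s'$ belong to $S$ and to the same interval,
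\begin{equation}\label{eq:secant}
s'-s\le\frac{CL}m,\qquad|v(s)-q(s,s')|\le\frac{2b}{s'-s}+\frac{CL}m .
\end{equation}

To prove \eqref{eq:enc1} we write $O^2\le m\sum_I|S\cap I|^2$, where $I$ runs over the $m$ intervals. For fixed $s<s'$ as above, the point $(x(s),v(s))$ lies in a deterministic set, described by $|x(s)-y(s)|\le b$, $|v(s)|\le L$ and \eqref{eq:secant}. By \eqref{eq:dens},
\[
\EE\,O^2\le CL^4mb^3\int_0^{CL/m}\min\Big(1,\frac bh+\frac1m\Big)^3dh\le CL^5mb^3\,(b+m^{-4}).
\]
The choice $m=\lceil b^{-1/4}\rceil$ gives \eqref{eq:enc1}.

We turn to \eqref{eq:enc2}. By \eqref{eq:dens} we have $\EE\,O\le CL^4b^3$, so the event $\{O\le2b\}$ contributes at most $CL^4b^4$. Its complement is the union of the events
\[
\Omega_m=\{2m^2b<O\le8m^2b\},\qquad m=1,2,4,8,\dots
\]
Since $O\le T$, at most $C\log(4/b)$ of them are nonempty. On $\Omega_m$ we use the division into $m$ intervals. Call $s\in S$ \emph{returning} if the same interval contains a point $s'\in S$ with $s'\ge s+mb$. In each interval the other points of $S$ have measure at most $mb$. Therefore the returning points have measure at least $O-m^2b\ge O/2$. By \eqref{eq:secant}, at a returning point $v(s)$ lies within distance $r=CL/m$ of the deterministic set
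\[
\{q(s,s'):s+b\le s'\le T\}.
\]
Let $\ell(s)$ be the variation of $q(s,\cdot)$ on $[s+b,T]$. This set can be covered by $1+\ell(s)/r$ balls of radius $r$, so its $r$-neighbourhood has volume at most $Cr^2(r+\ell(s))$. Moreover
\[
\ell(s)\le\int_{[s+b,T]}\frac{|Dy|(ds')}{s'-s}+\int_b^{T-s}\frac{|y(s+h)-y(s)|}{h^2}\,dh .
\]
Since $\int_0^{T-h}|y(s+h)-y(s)|\,ds\le h\Var y$, we get $\int\ell(s)\,ds\le C\log(4/b)\Var y$. Using \eqref{eq:dens} once more,
\[
\EE[O\one_{\Omega_m}]\le CL^4b^3m^{-2}(1+\Var y)\log(4/b).
\]
We multiply by $8m^2b$ and sum over $m$ to obtain \eqref{eq:enc2}.
\end{proof}

\section{Proof of Theorem \ref{teo:main}}\label{sec:proof}
The proof consists of six steps. The first two hold for both signs and will be used again in Section \ref{sec:chaos}. We assume that $N\ge3$ and $\eps_N\le1$, so that $\nu\ge1/N$, and that \eqref{eq:energy} holds if $\gamma=1$.

\medskip
\noindent\emph{Step 1. Freezing the field.}
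\medskip

For $j\ge2$ let
\[
a_j(t)=\frac1N\int_0^tK(X_j-X_1)\,ds
\]
be the impulse given by the first particle to the $j$-th one. Define
\begin{gather*}
M_t=-\frac1{\sqrt{2\nu}}\sum_{j\ge2}\int_0^ta_j\cdot dB_j,\qquad\Lambda_t=\exp\big(M_t-\tfrac12\langle M\rangle_t\big),\\
\sigma=T\wedge\inf\{t:\Lambda_t\notin(\tfrac12,2)\}.
\end{gather*}
Then $\QQ=\Lambda_\sigma\PP$ is a probability and
\begin{equation}\label{eq:PQ}
\tfrac12\PP\le\QQ\le2\PP .
\end{equation}
Let $\hat B_j(t)=B_j(t)+(2\nu)^{-1/2}\int_0^{t\wedge\sigma}a_j\,ds$ for $j\ge2$. By Girsanov's theorem, under $\QQ$ the processes $B_1$, $\hat B_j$ and $W_i$ are independent Brownian motions. They are independent of the initial data, whose law is unchanged.

Let $(\hat X_j,\hat V_j)_{j\ge2}$ be the solution of the system of $N-1$ particles with data $Z_j(0)$ and noises $\hat B_j,W_j$. On $[0,\sigma]$ the processes $(X_j,V_j-a_j)_{j\ge2}$ solve the same system. The noise is additive, so uniqueness holds path by path, and
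\begin{equation}\label{eq:same}
X_j(t)=\hat X_j(t)\qquad\text{for }t\le\sigma,\ j\ge2 .
\end{equation}
Thus, up to time $\sigma$, the first particle moves in the field
\[
F(t,x)=\frac1N\sum_{j\ge2}K(x-\hat X_j(t)).
\]
Let $\G$ be the $\sigma$-algebra generated by $B_1$, $W_1$ and $(Z_j(0),\hat B_j,W_j)_{j\ge2}$. The field $F$ is $\G$-measurable, and $Z_1(0)$ is independent of $\G$ under $\QQ$. Set
\[
\xi^v=\sqrt{2\kappa}\,W_1,\qquad\xi^x(t)=\sqrt{2\nu}\,B_1(t)+\int_0^t\xi^v\,ds,\qquad\xi_*=\sup_{t\le T}\big(|\xi^x|+|\xi^v|\big).
\]
Then $\EE\,\xi_*\le C\eps_N$, and on $[0,\sigma]$ the curves $x=X_1-\xi^x$ and $v=V_1-\xi^v$ satisfy
\begin{equation}\label{eq:ode}
\dot x=v,\qquad\dot v=F(t,x+\xi^x).
\end{equation}
Given $\G$, this is a fixed ordinary differential equation. Away from the positions of the other particles its vector field is continuous in $t$, smooth in $(x,v)$ and divergence-free. Its flow is therefore injective and volume preserving on its domain. Consequently, for all $t\le T$, $L>0$ and Borel sets $A\subset\R^6$,
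\begin{equation}\label{eq:Liou}
\QQ\big(t\le\sigma,\ f_0(Z_1(0))\le L,\ Z_1(t)\in A\ \big|\ \G\big)\le L|A| .
\end{equation}

We localize as follows. Let $J(t)=\frac1N\sum_{j\ge2}\int_0^t|K(X_1-X_j)|\,ds$. For $L\ge1$ set $\tau_L=0$ if $f_0(Z_1(0))>L$, and otherwise
\[
\tau_L=\sigma\wedge\inf\{t:|V_1(0)|+J(t)+|\xi^v(t)|\ge L\}.
\]
Before $\tau_L$ both $|v|$ and $|V_1|$ are at most $L$. By \eqref{eq:ode} and \eqref{eq:Liou}, the curve $x$ and the time $\tau_L$ satisfy the assumptions of Lemma \ref{lem:enc} under $\QQ(\,\cdot\,|\G)$. In addition, for every $\G$-measurable random function $h\ge0$,
\begin{equation}\label{eq:Lioux}
\EQ\big[\one_{t<\tau_L}\,h(X_1(t))\ \big|\ \G\big]\le CL^4\|h\|_1 .
\end{equation}

\medskip
\noindent\emph{Step 2. The cost of freezing.}
\medskip

We claim that
\begin{equation}\label{eq:cost}
\PP(\tau_L=\sigma<T)\le CL^4\eps_N .
\end{equation}
Let $I_j=\frac1N\int_0^{\tau_L}|K(X_1-\hat X_j)|\,dt$. By \eqref{eq:same},
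\begin{equation}\label{eq:qv}
\langle M\rangle_{\tau_L}\le\frac T{2\nu}\sum_{j\ge2}I_j^2 .
\end{equation}
Let $O_{j,b}$ be the measure of the set of times $t<\tau_L$ at which $|X_1-\hat X_j|\le b$. Equivalently $|x-y_j|\le b$, where the curve $y_j=\hat X_j-\xi^x$ is $\G$-measurable. Fix $b_0\in(0,1]$ and let $I_j^0$ be the part of $I_j$ which comes from distances at most $b_0$. Then
\[
I_j\le I_j^0+\frac CN\Big(1+\sum_bb^{-2}O_{j,b}\Big),
\]
where $b$ runs over the numbers $2^{-n}$ in $[b_0,1]$. By \eqref{eq:K1} and \eqref{eq:Lioux} we have $\EQ\sum_jI_j^0\le CL^4b_0$. Minkowski's inequality gives
\begin{equation}\label{eq:mink}
\EQ\Big(\sum_jI_j^2\Big)^{1/2}\le CL^4b_0+\frac C{\sqrt N}\Big(1+\sum_bb^{-2}\max_j\big(\EQ O_{j,b}^2\big)^{1/2}\Big).
\end{equation}

If $\gamma=-1$ we apply \eqref{eq:enc1} and take $b_0=N^{-4/9}$. The right-hand side of \eqref{eq:mink} is then at most $CL^4(b_0+N^{-1/2}b_0^{-1/8})\le CL^4N^{-4/9}$.

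If $\gamma=1$ we take $b_0=\nu$ and write
\[
y_j(t)=X_j(0)+\int_0^t(\hat V_j-\xi^v)\,ds+w_j(t),\qquad w_j=\sqrt{2\nu}\,(\hat B_j-B_1).
\]
We replace $w_j$ by the right-continuous step function which starts at $0$ and jumps to the current value of $w_j$ whenever the two differ by $b$. Let $n_{j,b}$ be the number of jumps in $[0,T]$. The increments of the martingale $w_j$ between the jump times are orthogonal, so $b^2\,\EQ n_{j,b}\le\EQ|w_j(T)|^2=12\nu T$. We obtain a $\G$-measurable curve $y_{j,b}$ with $|y_{j,b}-y_j|\le b$. By \eqref{eq:en}, applied to the $N-1$ particles,
\[
\EQ\Var y_{j,b}\le C(1+\nu/b)\le C\qquad\text{for }b\ge\nu .
\]
Now \eqref{eq:enc2}, with the curve $y_{j,b}$ and the radius $2b$, gives $\EQ O_{j,b}^2\le CL^5b^4(\log N)^2$. There are at most $C\log N$ values of $b$. Hence the right-hand side of \eqref{eq:mink} is at most $CL^4(\nu+N^{-1/2}(\log N)^2)$.

In both cases \eqref{eq:PQ} and \eqref{eq:qv} yield $\EE\langle M\rangle_{\tau_L}^{1/2}\le CL^4\eps_N$. By the Burkholder--Davis--Gundy inequality the same bound holds for $\EE|M_{\tau_L}|$. If $\tau_L=\sigma<T$ then $|\log\Lambda_{\tau_L}|=\log2$, so that $|M_{\tau_L}|\ge\frac14$ or $\langle M\rangle_{\tau_L}\ge\frac14$. Markov's inequality proves \eqref{eq:cost}.

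\medskip
\noindent\emph{Step 3. Control of large velocities.}
\medskip

From now on the assumptions of Theorem \ref{teo:main} are in force, so $\eps_N\to0$. We show that
\begin{equation}\label{eq:tau}
\lim_{L\to\infty}\limsup_{N\to\infty}\PP(\tau_L<T)=0 .
\end{equation}
Let $4\le m\le R$ and $\Omega=\{f_0(Z_1(0))\le m,\ |V_1(0)|\le m,\ \xi_*\le1\}$. Let $\rho(t,\cdot)$ be the density, under $\QQ(\,\cdot\,|\G)$, of $X_1(t)$ restricted to the event
\[
\Omega\cap\{t\le\sigma,\ R\le|V_1(t)|\le2R\}.
\]
By \eqref{eq:Liou} we have $\rho\le CmR^3$. By \eqref{eq:en} and \eqref{eq:PQ} we have $\EQ\|\rho(t)\|_1\le CR^{-2}$. Hence $\EQ\|\rho(t)\|_2^2\le CmR$.

Write $F=F'+F''$, where $F''$ is defined as $F$ with $K^{1/N}$ in place of $K$. Then $\|F'(t)\|_1\le1/N$, while \eqref{eq:K4} and \eqref{eq:en} give $\EQ\|F''(t)\|_2^2\le C$. Therefore
\[
\EQ\iint|F|\rho\,dxdt\le C\big(mR^3/N+\sqrt{mR}\,\big).
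\]
Suppose that $\Omega$ occurs and that $|V_1|$ reaches $2R$ by time $\sigma$. Then the integral of $|F(t,X_1)|$ over the times $t\le\sigma$ with $R\le|V_1|\le2R$ is at least $R-2\ge R/2$. It follows that
\[
\QQ\Big(\Omega,\ \sup_{t\le\sigma}|V_1|\ge2R\Big)\le C\big(mR^2/N+\sqrt{m/R}\,\big).
\]
On the rest of $\Omega$, \eqref{eq:Liou} and \eqref{eq:K1} bound the expectation of $J(\sigma)$ by $CmR^3$. If $L\ge4m$, then on $\Omega$ the inequality $\tau_L<\sigma$ forces $J(\sigma)\ge L/2$. Altogether
\[
\PP(\tau_L<\sigma)\le\PP(\Omega^c)+C\big(mR^2/N+\sqrt{m/R}+mR^3/L\big).
\]
We add \eqref{eq:cost} and let $N$, $L$, $R$ and $m$ tend to infinity in this order. This proves \eqref{eq:tau}.

\medskip
\noindent\emph{Step 4. A dual problem.}
\medskip

For $\mu\in\mathcal P(\C)$ let $\rho_\mu(t)$ be the law under $\mu$ of the position at time $t$. For $0<\delta\le\frac1{16}$ the field $E_\delta[\mu]=K_\delta\star\rho_\mu$ is bounded, continuous, and Lipschitz in $x$. Let $\Phi^\delta_{t,s}[\mu]$ be the volume preserving flow of $(v,E_\delta[\mu])$ from time $s$ to time $t$. For $\psi\in C^1_c(\R^6)$ the dual problem
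\begin{equation}\label{eq:dual}
\begin{aligned}
\partial_s\phi+v\cdot\nabla_x\phi+E_\delta[\mu]\cdot\nabla_v\phi&=0,\qquad s\in[0,T],\\
\phi(t,\cdot)&=\psi
\end{aligned}
\end{equation}
has the solution $\phi(s,\cdot)=\psi\circ\Phi^\delta_{t,s}[\mu]$. It satisfies
\begin{equation}\label{eq:defect}
\int_\C|\psi(z(t))-\phi(s,z(s))|\,d\mu(z)\le C\|\psi\|_{C^1}\,\Delta_{\delta,s}(\mu),
\end{equation}
where
\[
\Delta_{\delta,s}(\mu)=\int_\C1\wedge\sup_{t\le T}\big|z(t)-\Phi^\delta_{t,s}[\mu](z(s))\big|\,d\mu(z).
\]
In this step we find a function $\omega$ with $\omega(\delta)\to0$ as $\delta\to0$, such that
\begin{equation}\label{eq:omega}
\limsup_{N\to\infty}\EE\,\Delta_{\delta,s}(\mu^N)\le\omega(\delta)\qquad\text{for all }s\in[0,T].
\end{equation}
We use the logarithmic functional of \cite{CDL}, with different weights for positions and velocities as in \cite{BBC,ACF,LP}. By exchangeability it is enough to consider the first particle.

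Define $F_\delta$ and $G_\delta$ as $F$, with $K_\delta$ and $k_\delta$ respectively in place of $K$. Let $(Y,U)$ solve $\dot Y=U$, $\dot U=F_\delta(t,Y)$ with $(Y,U)(s)=Z_1(s)$. Set
\[
\lambda=|\log\delta|^{1/2},\qquad e(t)=\lambda|x(t)-Y(t)|+|v(t)-U(t)|,
\]
with $(x,v)$ as in \eqref{eq:ode}. We work on the event $\Omega'=\{\tau_L=T,\ \lambda\xi_*\le\delta\}$. There $e(s)\le\delta$ and $|X_1-Y|\le(\delta+e)/\lambda$. By \eqref{eq:ode} and \eqref{eq:K2},
\begin{equation}\label{eq:log}
\Big|\frac d{dt}\log(\delta+e)\Big|\le\lambda+\frac{|F-F_\delta|(t,X_1)}\delta+\frac C\lambda\big(G_\delta(t,X_1)+G_\delta(t,Y)\big).
\end{equation}
If $e$ reaches $\sqrt\delta$, the integral of the right-hand side over the times at which $e\le1$ is at least $\log(1/(2\sqrt\delta))\ge\lambda^2/4$.

The point $(Y,U)(t)$ is the image of $Z_1(s)$ under a $\G$-measurable volume preserving map. By \eqref{eq:Liou} its conditional density on $\Omega'$ is at most $L$. Since $|U|\le L+1$ where $e\le1$, the analogue of \eqref{eq:Lioux} holds for $Y(t)$ on $\Omega'\cap\{e(t)\le1\}$. By \eqref{eq:K1}, and because $k_\delta\le1$ outside the unit ball, the expectation on $\Omega'$ of the integral above is at most
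\[
CL^4\big(\lambda+1+\lambda^{-1}|\log\delta|\big)\le CL^4\lambda .
\]
Hence $\PP(\Omega',\ \sup e\ge\sqrt\delta)\le CL^4/\lambda$. On the rest of $\Omega'$ we have $|Z_1-(Y,U)|\le2\sqrt\delta$ at all times.

By \eqref{eq:same}, on $\Omega'$ the fields $F_\delta$ and $E_\delta[\mu^N]$ differ by at most $\delta^{-2}/N$. For fixed $\delta$, Gronwall's lemma shows that their flows differ by $O(1/N)$. We conclude that \eqref{eq:omega} holds with
\[
\omega(\delta)=2\sqrt\delta+\inf_{L\ge1}\Big\{\limsup_{N\to\infty}\PP(\tau_L<T)+CL^4|\log\delta|^{-1/2}\Big\},
\]
which tends to zero by \eqref{eq:tau}.

\medskip
\noindent\emph{Step 5. Existence of the limit and a duality formula.}
\medskip

The curve $t\mapsto\Phi^\delta_{t,0}[\mu^N](Z_1(0))$ has initial law $f_0$ and acceleration bounded by $\delta^{-2}$. For fixed $\delta$ the laws of these curves are thus tight in $\C$. By \eqref{eq:omega} with $s=0$, so are the laws of $Z_1$. By exchangeability this is equivalent to the tightness of the laws of $\mu^N$, see \cite[Chapter I, Proposition 2.2]{Sz}. Let $\mu$ be the limit in law of a subsequence. By the law of large numbers its initial marginal is almost surely $f_0$.

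If $\mu_n\to\mu_\infty$ in $\mathcal P(\C)$, the fields $E_\delta[\mu_n]$ converge pointwise, and they are uniformly bounded and uniformly Lipschitz in $x$. Their flows then converge locally uniformly. Hence $\Delta_{\delta,s}$ is bounded and continuous on $\mathcal P(\C)$, and \eqref{eq:omega} gives $\EE\,\Delta_{\delta,s}(\mu)\le\omega(\delta)$.

Choose $\delta_k\to0$ with $\sum_k\omega(\delta_k)<\infty$. By Fubini's theorem, almost surely the set
\[
\mathcal T=\{s\in[0,T]:\Delta_{\delta_k,s}(\mu)\to0\}
\]
contains $0$ and has full measure. We fix such a realization of $\mu$, with initial marginal $f_0$. The rest of the proof is deterministic. Write $\Phi^k=\Phi^{\delta_k}[\mu]$. From \eqref{eq:defect} we obtain the duality formula
\begin{equation}\label{eq:duality}
\int_\C\psi(z(t))\,\theta(z(0))\,d\mu=\lim_{k\to\infty}\int_\C\psi\big(\Phi^k_{t,s}(z(s))\big)\,\theta(z(0))\,d\mu
\end{equation}
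for all $s\in\mathcal T$, $t\in[0,T]$, $\psi\in C^1_c(\R^6)$ and all bounded Borel functions $\theta$.

\medskip
\noindent\emph{Step 6. Renormalization.}
\medskip

Let $f(t)$ be the marginal of $\mu$ at time $t$, and let $P^k_th=h\circ\Phi^k_{0,t}$. The operator $P^k_t$ is an isometry of every $L^p(\R^6)$, and its adjoint is the composition with $\Phi^k_{t,0}$. Fix $m$, set $\theta=\one_{\{f_0\le m\}}$ and $h=\theta f_0$, and let $h_t$ be the marginal at time $t$ of the measure $\theta(z(0))\mu$.

Formula \eqref{eq:duality} with $s=0$ says that $P^k_th\to h_t$ in the sense of distributions. Therefore $h_t$ is a function with $0\le h_t\le m$, and the convergence is weak in $L^2$. The measure $f(t)-h_t$ is nonnegative with mass $\|f_0-h\|_1$. Letting $m\to\infty$ we find that $f(t)\in L^1(\R^6)$ for every $t$.

Now let $t\in\mathcal T$. Exchanging the roles of the times $0$ and $t$ in \eqref{eq:duality}, we get
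\[
\int\psi h\,dz=\lim_{k\to\infty}\int(P^k_t\psi)\,h_t\,dz .
\]
By density this holds for all $\psi\in L^2$, and the choice $\psi=h$ gives
\[
\|h_t\|_2^2=\|h\|_2^2=\|P^k_th\|_2^2 .
\]
Thus $P^k_th\to h_t$ strongly in $L^2$. These functions are nonnegative and have the same integral, so they converge in $L^1$ as well. Letting $m\to\infty$ we deduce that $f^k(t):=P^k_tf_0$ converges to $f(t)$ in $L^1(\R^6)$. By dominated convergence, $f^k\to f$ in $L^1((0,T)\times\R^6)$.

Since $\beta(f^k(t))=\beta(f_0)\circ\Phi^k_{0,t}$, identity \eqref{eq:ren} holds with $f^k$ and $K_{\delta_k}\star\rho_f$ in place of $f$ and $E$. The functions $\beta(f^k)$ are uniformly bounded and converge in measure to $\beta(f)$, while by \eqref{eq:K1}
\[
\sup_{t\le T}\|K_{\delta_k}\star\rho_f(t)-K\star\rho_f(t)\|_1\le\delta_k .
\]
We may therefore pass to the limit, and $f$ is a renormalized solution of \eqref{eq:VP}.\qed

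\section{Proof of Theorem \ref{teo:chaos}}\label{sec:chaos}
We may assume that $\eps_N\le1$. The datum $f_0$ is bounded with compact support, so Steps 1 and 2 of Section \ref{sec:proof} apply. The field $E=K\star\rho_f$ is bounded and, by \eqref{eq:K3}, has modulus of continuity $C\varpi$ in $x$. Hence the characteristics are unique and they transport $f$, see \cite{AC}. Fix $R$ such that $|\bar V_i|\le R-1$ on $[0,T]$, and set
\begin{gather*}
d_i(t)=1\wedge\sup_{s\le t}|Z_i(s)-\bar Z_i(s)|,\qquad D(t)=\EE\,d_1(t),\\
\vartheta=T\wedge\inf\{t:d_1(t)=1\}.
\end{gather*}

\medskip
\noindent\emph{Step 1. The field stays frozen until time $\vartheta$.}
\medskip

Let $\rho(t,\cdot)$ be the density, under $\QQ(\,\cdot\,|\G)$, of $X_1(t)$ restricted to $\{t<\sigma\wedge\vartheta\}$. On this event $|V_1(t)|\le R$. Thus \eqref{eq:Liou} gives
\begin{equation}\label{eq:rho}
\|\rho(t)\|_\infty\le C,\qquad\|\rho(t)\|_1\le1,
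\end{equation}
and in particular $\EE\,J(\sigma\wedge\vartheta)\le C$. If $\sigma<\vartheta$, then either $\tau_L=\sigma<T$ or $\tau_L<\sigma\wedge\vartheta$. For $L\ge\max(2R,\|f_0\|_\infty)$ the second alternative implies $J(\sigma\wedge\vartheta)+\xi_*\ge L/2$. By \eqref{eq:cost}, taking $L$ of order $\eps_N^{-1/5}$,
\begin{equation}\label{eq:p}
p_N:=\PP(\sigma<\vartheta)\le CL^4\eps_N+C/L\le C\eps_N^{1/5}.
\end{equation}

\medskip
\noindent\emph{Step 2. Stability.}
\medskip

On the event $\{\vartheta\le\sigma\}$ we subtract the equations for $Z_1$ and $\bar Z_1$ up to time $t\wedge\vartheta$. By \eqref{eq:PQ} and the concavity of $\varpi$,
\begin{equation}\label{eq:D}
D(t)\le p_N+C\eps_N+C\int_0^t\varpi(D)\,ds+2\,\EQ\int_0^t\!\!\int|F-E|\,\rho\,dxds .
\end{equation}
Let $\bar F(s,x)=\frac1N\sum_{j\ge2}K(x-\bar X_j(s))$. Under $\QQ$ the points $\bar X_j(s)$ are independent with density $\rho_f(s)$. Split $K=K^r+(K-K^r)$. The first part contributes to $\bar F-E$ a term whose squared $L^2$ norm has expectation at most $C\|K^r\|_2^2/N\le C/(Nr)$. The second part contributes a term of $L^1$ norm at most $2r$. With $r=N^{-1/3}$, \eqref{eq:rho} gives
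\[
\EQ\int|\bar F-E|\,\rho\,dx\le CN^{-1/3}\le C\eps_N^{2/3}.
\]
Next, $\PP(\sigma<s)\le p_N+\PP(\vartheta<s)\le p_N+D(s)$. By \eqref{eq:same} and exchangeability,
\[
\EQ\big[1\wedge|\hat X_j(s)-\bar X_j(s)|\big]\le\QQ(\sigma<s)+\EQ d_j(s)\le2p_N+4D(s).
\]
Then \eqref{eq:K3}, \eqref{eq:rho} and the concavity of $\varpi$ yield
\[
\EQ\int|F-\bar F|\,\rho\,dx\le C\varpi(p_N)+C\varpi(D(s)).
\]
Inserting these bounds and \eqref{eq:p} in \eqref{eq:D}, we arrive at
\[
D(t)\le C\eps_N^{1/6}+C\int_0^t\varpi(D(s))\,ds .
\]
Osgood's lemma gives $D(T)\le C\eps_N^{\,c}$ with $c=\frac16\exp(-CT)$.\qed

\end{document}
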